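\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lo}{\mathscr{L}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Sharp Brauer induction]{A sharp form of Brauer's induction theorem, and the zeros and poles of Artin--Hecke $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The zeros of a Dedekind zeta function in a box can be counted by means of the functional equation. Kadiri and Ng \cite{KN} did this with explicit constants, as a step towards the least prime in the Chebotarev density theorem. For a non-abelian $L$-function which is not known to be holomorphic, the same argument gives only the number of zeros minus the number of poles. The general remedy is Brauer's induction theorem \cite{Br}, which writes the function as a quotient of products of Hecke $L$-functions. Every estimate obtained in this way loses a factor equal to the total degree of those Hecke $L$-functions. In this paper we determine how large that total degree has to be in terms of the dimension alone, including the leading constant in the exponent.

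Let $\chi$ be a virtual character of a finite group $G$. By Brauer's theorem,
\begin{equation}\label{eq:brauer}
 \chi=\sum_i a_i\Ind_{H_i}^G\lambda_i,
\end{equation}
where the $a_i$ are integers and $\lambda_i$ is a linear character of a subgroup $H_i$. The \emph{monomial norm} of $\chi$ is
\[
 \|\chi\|=\min\sum_i|a_i|\,[G:H_i],
\]
the minimum being taken over all such expressions. Let $B(d)$ be the supremum of $\|\chi\|$ over all characters of degree at most $d$ of all finite groups. Throughout, we write
\[
 \ell=\log_2d.
\]
Our main result is the following.

\begin{theorem}\label{upper}
There is an absolute constant $A$ such that every character $\chi$ of degree $d$ of a finite group $G$ satisfies
\[
 \log_2\|\chi\|\le2\ell^2+A\,\ell\log_2(\ell+1).
\]
If $G$ is solvable, then $\|\chi\|\le d^{A}$.
\end{theorem}

Thus every $d$-dimensional representation becomes a sum of monomial representations once we add to it a suitable sum of monomial representations, of total dimension $d^{O(\log d)}$.

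We know of no earlier estimate for $B(d)$ beyond the bound $\exp(O(d\log d))$ which can be extracted from Jordan's theorem. That route cannot give more. Collins \cite{Co} showed that the best constant in Jordan's theorem is $(d+1)!$ for $d\ge71$, and the elementary subgroups used in Brauer's proof have index of about this size in $S_{d+1}$. Snaith \cite{Sn}, Boltje \cite{Bo} and Symonds \cite{Sy} gave canonical expressions of the form \eqref{eq:brauer}; their concern was functoriality rather than size. Cho, Lemke Oliver and Zaman \cite{CLZ} used economical character identities, notably for symmetric groups, to bound the least prime with a given cycle type.

For rational characters, Hecke $L$-functions may be replaced by Dedekind zeta functions.

\begin{corollary}\label{dedekind}
Let $\chi$ be a rational-valued Artin character of degree $d\ge2$ over a number field $K$. There are finite extensions $E_i/K$ and rational numbers $c_i$ such that
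\[
 L(s,\chi)=\prod_i\zeta_{E_i}(s)^{c_i}\quad(\Re s>1),\qquad
 \sum_i|c_i|\,[E_i:K]\ll B(d)(\log d)^2.
\]
\end{corollary}

The second theorem shows that the constant $2$ in Theorem \ref{upper} is optimal, even when complex coefficients are allowed.

\begin{theorem}\label{lower}
There is an absolute constant $A'$ with the following property. For every sufficiently large $d$, there is a character $\chi$ of degree $d$ of a finite group $G$ such that, in every expression \eqref{eq:brauer} with $a_i\in\C$, the terms with
\[
 \log_2[G:H_i]\ge2\ell^2-A'\ell^{3/2}
\]
satisfy $\sum|a_i|\ge d^{-2}$. Consequently,
\[
 \log_2B(d)=2(\log_2d)^2+O\big((\log d)^{3/2}\big).
\]
\end{theorem}

In particular there is no polynomial bound. The extremal examples are not the symmetric groups, as they are in Jordan's theorem, but the complex Clifford groups, whose projective image is $2^{2n}.\Sp_{2n}(2)$.

We now return to zeros in boxes. Let $K$ be a number field of degree $n_K$ and absolute discriminant $d_K$. Let $\rho$ be a continuous unitary representation of dimension $d$ of the Weil group $W_K$. Its $L$-function $L(s,\rho)$ was introduced by Weil \cite{We}; these \emph{Artin--Hecke $L$-functions} include all Artin $L$-functions and their twists by unitary Hecke characters of any infinity type. Let $\mathfrak f(\rho)$ be the conductor and $\prod_{j=1}^{dn_K}\Gamma_{\mathbb R}(s+\kappa_j)$ the gamma factor. The logarithm of the analytic conductor is
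\[
 \Lo(\rho,t)=\log\big(d_K^{\,d}\,N\mathfrak f(\rho)\big)+\sum_{j=1}^{dn_K}\log(|\kappa_j+it|+3).
\]

\begin{theorem}\label{zeros}
For all real $t$,
\begin{equation}\label{eq:count}
 \sum_{|\Re\varrho|\le3,\ |\Im\varrho-t|\le1}\big|\ord_{s=\varrho}L(s,\rho)\big|\ll B(d)\Lo(\rho,t).
\end{equation}
For $s=\sigma+it$ with $-\frac12\le\sigma\le2$,
\begin{equation}\label{eq:logder}
 \frac{L'}{L}(s,\rho)=\sum_{|s-\varrho|<1}\frac{\ord_{w=\varrho}L(w,\rho)}{s-\varrho}+O\big(B(d)\Lo(\rho,t)\big).
\end{equation}
The implied constants are absolute. If $\rho$ has solvable image, $B(d)$ may be replaced by $d^A$.
\end{theorem}

Since $d\le\Lo(\rho,t)$, a unit box contains at most $\exp(O((\log\log Q)^2))$ zeros and poles, where $Q$ is the analytic conductor. This holds uniformly in the field and the dimension. As a consequence, the Riemann hypothesis by itself gives cancellation in sums over primes of quasi-polylogarithmic length. Write $-\frac{L'}{L}(s,\rho)=\sum_n\Lambda_\rho(n)n^{-s}$.

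\begin{corollary}\label{primes}
Let $\rho$ be irreducible of dimension $d\ge2$. Suppose that all zeros and poles of $L(s,\rho)$ with $0<\Re s<1$ lie on $\Re s=\frac12$. Then, for $x\ge1$,
\[
 \sum_n\Lambda_\rho(n)e^{-n/x}\ll B(d)\,\Lo(\rho,0)\sqrt x .
\]
\end{corollary}

Bellotti and Wong \cite{BW} count the zeros of Artin $L$-functions under the assumption of holomorphy, and Lemke Oliver, Thorner and Zaman \cite{LTZ} proved an approximate form of holomorphy in families. Proofs of the extended Riemann hypothesis and of Artin's holomorphy conjecture have very recently been announced; see the preprints of Liu \cite{Liu1,Liu2}, which build on work of OpenAI and of Alp\"oge. We do not use these results. They would remove the factor $B(d)$ from Theorem \ref{zeros} when $\rho$ has finite image, and they have no bearing on Theorems \ref{upper} and \ref{lower}. To our knowledge, holomorphy is still open for general representations of $W_K$, and we do not prove it here.

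The proof of Theorem \ref{upper} has three parts. The first is a version of Brauer's theorem whose cost is almost linear in the order of the group, provided that the group has few classes and no elements of large order (Lemma \ref{linear}). A merely polynomial bound would lose the constant $2$. The second is a separate treatment of the alternating groups, whose orders are too large for that lemma. The third is the standard reduction of linear groups by Clifford theory, as in \cite{As,Co}. The proofs of Theorems \ref{upper} and \ref{lower} depend on the classification of finite simple groups, except in the solvable case.

\medskip
\noindent{\it Conventions and Notation}. All implied constants are absolute. We call a representation \emph{monomial} if it is a direct sum of lines which are permuted by the group; equivalently, it is a sum of representations induced from linear characters. The ring of virtual characters of $G$ is $R(G)$. We write $k(G)$ for the number of conjugacy classes, $m(G)$ for the largest order of an element, and
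\[
 \nu(G)=k(G)m(G)\le|G|^2.
\]
If $N$ is normal in $G$, then $k(G)\le k(N)k(G/N)$ by \cite{Ga}, and hence $\nu(G)\le\nu(N)\nu(G/N)$.

\section{Properties of the monomial norm}

By definition, $\|\theta\|$ is the least value of $\dim P+\dim N$ over monomial representations $P,N$ with $\theta=\chi_P-\chi_N$.

\begin{lemma}\label{formal}
Let $\theta,\theta'\in R(H)$.
\begin{itemize}
\item[(i)] $\|\theta+\theta'\|\le\|\theta\|+\|\theta'\|$ and $\|\theta\theta'\|\le\|\theta\|\|\theta'\|$.
\item[(ii)] If $H\le G$, then $\|\Ind_H^G\theta\|\le[G:H]\|\theta\|$.
\item[(iii)] If $f:G\to H$ is a homomorphism, then $\|\theta\circ f\|\le\|\theta\|$, with equality when $f$ is onto.
\item[(iv)] If $\theta$ is the character of a representation $U$, then the character of $H\wr S_k$ on $U^{\otimes k}$ has norm at most $\|\theta\|^k$.
\end{itemize}
\end{lemma}

\begin{proof}
Sums, tensor products, induction and pullback preserve monomial representations. This gives (i), (ii) and the inequality in (iii).

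Suppose that $f$ is onto, with kernel $J$, and that $\theta\circ f=\chi_P-\chi_N$. Then $\theta=\chi_{P^J}-\chi_{N^J}$. The span of each $J$-orbit of lines has a space of $J$-invariants of dimension at most one, and $G$ permutes these orbits. Hence $P^J$ and $N^J$ are monomial, and (iii) follows.

For (iv), the trace of $(h_1,\dots,h_k;\tau)$ on $U^{\otimes k}$ is $\prod_c\theta(h_c)$. Here $c$ runs over the cycles of $\tau$, and $h_c$ is the product of the $h_i$ along $c$. Insert an optimal expression $\theta=\chi_P-\chi_N$ and expand. The result is
\[
 \sum_{I=\tau(I)}(-1)^{|I|}\sgn(\tau|_I)\prod_{c\not\subset I}\chi_P(h_c)\prod_{c\subset I}\chi_N(h_c),
\]
where $I\subset\{1,\dots,k\}$. The terms with $|I|=j$ give $(-1)^j$ times the character induced from the monomial representation $P^{\otimes(k-j)}\boxtimes(N^{\otimes j}\otimes\sgn)$ of $(H\wr S_{k-j})\times(H\wr S_j)$. The degrees of these induced characters add up to $(\dim P+\dim N)^k$.
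\end{proof}

Let $V$ have dimension $d$, and let $X$ be a finite subgroup of $\PGL(V)$. Its preimage $\widetilde X$ in $\SL(V)$ is a central extension of $X$ by the group $Z$ of $d$-th roots of unity. We put $\|X\|=\|\chi_V\|$, where $\chi_V$ is the character of $\widetilde X$ on $V$. We call $X$ irreducible or primitive when $\widetilde X$ is.

\begin{lemma}\label{proj}
{\rm(i)} If $\chi$ is the character of a representation $\pi:G\to\GL(V)$ whose projective image lies in $X$, then $\|\chi\|\le\|X\|$.

{\rm(ii)} Suppose that $\chi_V=\sum a_i\Ind_{H_i}^{\widetilde X}\lambda_i$ with $a_i\in\C$. After deleting some terms, and replacing $H_i$ by $H_iZ$ in the others, we may arrange that $\lambda_i(z)=z$ for all $z\in Z$. The remaining coefficients are unchanged.
\end{lemma}

\begin{proof}
(i) Let $\Gamma$ be the group of pairs $(g,x)\in G\times\widetilde X$ such that $\pi(g)=c(g,x)x$ for some scalar $c(g,x)$. Then $\Gamma$ maps onto $G$ and $c$ is a linear character of $\Gamma$. On $\Gamma$ we have $\chi=c\chi_V$, so Lemma \ref{formal} applies.

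(ii) The character $\Ind_{H_i}^{H_iZ}\lambda_i$ is the sum of the extensions of $\lambda_i$ to $H_iZ$. At most one of these is the identity map on $Z$. Now project the given identity onto the space of class functions satisfying $f(zx)=zf(x)$.
\end{proof}

\section{Proof of Theorem \ref{upper}}

\subsection{A bound in terms of the order of the group}

\begin{lemma}\label{linear}
If $\chi$ is a character of a group $G\ne1$, then
\[
 \|\chi\|\le4\chi(1)\,\nu(G)\,|G|\,(\log_2|G|)^2.
\]
\end{lemma}

\begin{proof}
Put $M=|G|$, $J=\log_2M$, $k=k(G)$ and $m=m(G)$. Call $\sum|a_i|[G:H_i]$ the \emph{cost} of an expression \eqref{eq:brauer}. It suffices to express the trivial character with integer coefficients, nilpotent subgroups, and cost at most $4kmJ^2M$. Indeed, $\chi\Ind_E^G\lambda=\Ind_E^G(\lambda\chi|_E)$, and every representation of a nilpotent group $E$ is monomial.

\emph{Step 1: reduction to cyclic subgroups.} Let $\Lambda_j\subset R(G)\cong\Z^k$ be the subgroup generated by the $\Ind_E^G\lambda$ for which either $E$ is cyclic, or $E$ is nilpotent and $|E|$ has at most $j$ prime factors, counted with multiplicity. Brauer's theorem holds with nilpotent subgroups, so $\Lambda_{\lfloor J\rfloor}=R(G)$.

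For each non-cyclic nilpotent $E$, choose a prime $p=p(E)$ and a quotient $E/N\cong(\Z/p)^2$. Let $E_0,\dots,E_p$ be the subgroups strictly between $N$ and $E$. Then $p\cdot1_E=\sum_i\Ind_{E_i}^E1-\Ind_N^E1$, and so
\[
 p\Ind_E^G\lambda=\sum_{i=0}^p\Ind_{E_i}^G(\lambda|_{E_i})-\Ind_N^G(\lambda|_N).
\]
Hence the generators of $\Lambda_j/\Lambda_{j-1}$ with $p(E)=p$ span a vector space over $\F_p$. This space is a subquotient of $\Z^k$, so it has a basis consisting of at most $k$ of those generators. There are at most $J$ values of $p$ and at most $J$ values of $j$. Descending through the filtration, we obtain
\begin{equation}\label{eq:eta}
 1_G=\eta+\sum_{i=1}^{u}a_i\Ind_{H_i}^G\lambda_i,
\end{equation}
where $\eta\in\Lambda_0$, $u\le kJ^2$, the $H_i$ are nilpotent, and $0\le a_i\le\min(m,|H_i|)$. The sum in \eqref{eq:eta} has cost at most $uM$. Since $\sum_g|\Ind_H^G\lambda(g)|\le\sum_g\Ind_H^G1(g)=M$, we also have
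\begin{equation}\label{eq:l1}
 \sum_{g\in G}|\eta(g)|\le M(1+um).
\end{equation}

\emph{Step 2: an expression for $\eta$ with real coefficients.} Let $S$ be the set of conjugacy classes of pairs $(C,\lambda)$, with $C$ cyclic and $\lambda$ a linear character of $C$. Then $|S|\le km$. Let $\Psi:\Z^S\to R(G)$ be the induction map, so that $\Lambda_0$ is its image. If $C=\langle g\rangle$, the indicator function of the class of $g$ is
\[
 \frac1{|C_G(g)|}\sum_\lambda\overline{\lambda(g)}\Ind_C^G\lambda .
\]
The cost of this expression is the size of the class. By \eqref{eq:l1}, we have $\eta=\Psi z$ for some $z\in\C^S$ of cost at most $M(1+um)$. As $\Psi$ is an integer matrix and $\eta$ an integer vector, we may replace $z$ by its real part.

\emph{Step 3: rounding.} For $D\le C$ with $C$ cyclic, and a linear character $\lambda$ of $D$, the vector
\begin{equation}\label{eq:rel}
 (D,\lambda)-\sum_{\lambda'|_D=\lambda}(C,\lambda')
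\end{equation}
lies in $\ker\Psi$ and has cost at most $2M$. We claim that these vectors span the kernel of $\Psi$ over $\C$, and hence over $\mathbb R$. Let $\varphi$ be a linear functional on $\C^S$ which kills them, and put $f_C=\sum_\lambda\varphi(C,\lambda)\overline\lambda$. The functions $f_C$ are compatible with restriction and conjugation, so they are the restrictions of a class function $f$ on $G$. By Frobenius reciprocity,
\[
 \varphi(C,\lambda)=\frac1M\sum_{g\in G}f(g)\Ind_C^G\lambda(g).
\]
Thus $\varphi$ factors through $\Psi$, which proves the claim.

Since $\eta\in\Lambda_0$, there is some $z_0\in\Z^S$ with $\Psi z_0=\eta$. Write $z-z_0=\sum c_jr_j$, with $c_j$ real, using at most $km$ vectors $r_j$ of the form \eqref{eq:rel}. Then
\[
 z_0+\sum\lfloor c_j\rfloor r_j=z-\sum\{c_j\}r_j
\]
is an integer vector with image $\eta$ and cost at most $M(1+um)+2kmM$. The total cost in \eqref{eq:eta} is therefore at most $M(u+1+um+2km)$. Since $k,m\ge2$ and $J\ge1$, this is at most $4kmJ^2M$.
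\end{proof}

We apply the lemma to $\widetilde X$, for which $|\widetilde X|=d|X|$ and $\nu(\widetilde X)\le d^2\nu(X)$. For $d\ge2$ this gives
\begin{equation}\label{eq:order}
 \log_2\|X\|\le\log_2|X|+O\big(\log(d\,\nu(X))+\log\log(4|X|)\big),
\end{equation}
and in particular
\begin{equation}\label{eq:crude}
 \|X\|\le(d|X|)^{O(1)}.
\end{equation}

\subsection{Three families of groups}

For a non-abelian simple group $T$, let $e(T)$ be the least dimension of a non-trivial projective representation over $\C$. We use the following form of the bounds of Landazuri and Seitz \cite{LS}; see also \cite[\S5.3]{KL}. The implied constants absorb their finitely many exceptions.
\begin{equation}\label{eq:table}
\begin{array}{l|l|l}
 T& e(T)\gg&|T|\le\\ \hline
 \mathrm{PSL}_N(q),\ \mathrm{PSU}_N(q)&q^{N-1}&q^{N^2}\\
 \mathrm{PSp}_N(q),\ q\text{ odd}&q^{N/2}&q^{N(N+1)/2}\\
 \mathrm{PSp}_N(q),\ q\text{ even}&q^{N-1}&q^{N(N+1)/2}\\
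 \mathrm{P}\Omega^\epsilon_N(q),\ N\ge7&q^{N-3}&q^{N(N-1)/2}\\
 \text{exceptional type over }\F_q&q&q^{248}
\end{array}
\end{equation}
We also use the theorem of Liebeck and Pyber \cite{LP} that $k(T)\le(6q)^{l}$ for a simple group of Lie type of untwisted rank $l$ over $\F_q$.

If $T\subset\PGL(V)$ is non-abelian simple and irreducible, then its centralizer in $\PGL(V)$ is trivial. Indeed, a lift of a centralizing element commutes with $\widetilde T$ up to a linear character of $T$. That character is trivial, and Schur's lemma applies. The normalizer of $T$ therefore embeds in $\Aut(T)$.

\begin{lemma}\label{simple}
Let $d\ge2$. Suppose that $X\subset\PGL(V)$ has an irreducible normal subgroup $T$ which is non-abelian simple. Then
\[
 \log_2\|X\|\le2\ell^2+O(\ell\log(\ell+1)).
\]
\end{lemma}

\begin{proof}
We have $T\le X\le\Aut(T)$ and $e(T)\le d\le|T|^{1/2}$. By \eqref{eq:crude} we may ignore finitely many $T$, so we assume that $T$ is of Lie type or alternating.

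\emph{Groups of Lie type.} If $T$ is exceptional, then $|X|\le d^{O(1)}$ and \eqref{eq:crude} suffices. Each classical row of \eqref{eq:table} has the form
\[
 e(T)\gg q^a,\qquad|T|\le q^{\beta a^2+O(a)},\qquad\beta\le2,\quad N\ll a.
\]
Thus $a\log_2q\le\ell+O(1)$. Since $|\Out(T)|\ll N\log q$, it follows that $\log_2|X|\le2\ell^2+O(\ell)$. Elements of $\GL_N(q^2)$ have order less than $q^{2N}$, and $k(T)\le(6q)^N$. Hence $\nu(X)\le\nu(T)|\Out(T)|^2\le d^{O(1)}$, and the result follows from \eqref{eq:order}.

\emph{Alternating groups.} Let $T=A_n$. If $n\le100\ell$, then \eqref{eq:crude} suffices. Suppose that $n>100\ell$, so that $n>100$ and $d<2^{n/100}$. By Schur \cite{Sc}, the multiplier of $A_n$ has order two, and the faithful representations of the double cover have dimension at least $2^{\lfloor n/2\rfloor-1}>d$. So $V$ comes from a linear representation of $A_n$. This is a constituent of an irreducible representation of $S_n$, with character $\chi^\lambda$ of degree $f^\lambda\le2d$. Transposing $\lambda$ if necessary, we may assume that $a=\lambda_1\ge\lambda_1'$. Put $k=n-a$.

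For $j\le\min(k,a)$ we have
\begin{equation}\label{eq:tableaux}
 f^\lambda\ge\binom aj .
\end{equation}
To see this, take a subdiagram consisting of the first row and $j$ further cells. Put $1,\dots,j$ at the start of the first row. Any $j$ of the remaining $a$ entries can then be placed below the first row to form a standard tableau.

All hook lengths are at most $2a$, so $f^\lambda\ge(n/2ea)^n$. This forces $a>n/11$. If $k\ge\lfloor a/2\rfloor$, then \eqref{eq:tableaux} gives $f^\lambda\ge2^{n/22-1}>2d$, which is impossible. Thus $k<a/2$. It follows that $\lambda\ne\lambda'$, so $\chi^\lambda$ remains irreducible on $A_n$, and
\[
 d=f^\lambda\ge(a/k)^k\ge2^k,\qquad k\ge1.
\]
Since $\Aut(A_n)=S_n$, the group $X$ lies in the projective image of $S_n$ on $V$.

The Jacobi--Trudi formula writes $\chi^\lambda$ as a signed sum of at most $(k+1)!$ permutation characters. These are induced from Young subgroups with parts $\lambda_i-i+w(i)$, where $w$ is a permutation. The first part is at least $a$, so each subgroup has index at most $n^k$. As $n<3a/2$ and $(k+1)!\le(2k)^k$, we obtain
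\[
 \|X\|\le\|\chi^\lambda\|\le(k+1)!\,n^k\le(3k^2)^k(a/k)^k\le(3k^2)^kd .
\]
Since $k\le\ell$, this gives $\log\|X\|\ll\ell\log(\ell+1)$.
\end{proof}

The structural part of the next lemma is classical. We include its proof because the details are needed again in Section 4.

\begin{lemma}\label{clifford}
Let $d\ge2$. Let $W\subset\PGL(V)$ be an irreducible elementary abelian $p$-group, and let $Y$ be its normalizer in $\PGL(V)$. Then $d=p^n$ and $|W|=p^{2n}$ for some $n$, and lifts of the elements of $W$ form a basis of $\End(V)$. The commutator of lifts is a symplectic form on $W$, and $Y/W\cong\Sp_{2n}(p)$. Moreover,
\[
 \log_2\|Y\|\le2\ell^2+O(\ell).
\]
\end{lemma}

\begin{proof}
The commutator form is non-degenerate by Schur's lemma. The lifts span $\End(V)$ by irreducibility. They are linearly independent, since they are eigenvectors with distinct characters for conjugation by $W$. Thus $|W|=d^2$.

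An element centralizing $W$ multiplies the lifts by a character of $W$. It therefore acts on $\End(V)$ in the same way as some element of $W$, and equals that element. So $Y/W$ embeds in $\Sp_{2n}(p)$. Any symplectic basis of $W$ has lifts with $p$-th power $1$. These relations and the commutation relations form a presentation of the algebra $\End(V)$, by a count of dimensions. Hence any two symplectic bases are related by an automorphism of $\End(V)$, that is, by an element of $\PGL(V)$. The embedding is therefore onto.

Finally, $|Y|\le p^{2n^2+3n}$, so $\log_2|Y|\le2\ell^2+3\ell$. As in Lemma \ref{simple}, we have $\nu(Y)\le p^{O(n)}=d^{O(1)}$. Now apply \eqref{eq:order}.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{upper}]
Put $\Phi(x)=2x^2+Ax\log_2(x+1)$ and $b(d)=2^{\Phi(\log_2d)}$. We choose $A$ so large that the bounds in Lemmas \ref{simple} and \ref{clifford} are at most $\Phi(\ell)$. Both $\Phi(x)/x$ and the sequence $b(d)/d$ are non-decreasing. Hence
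\[
 b(d_1)+b(d_2)\le b(d_1+d_2),\qquad d_1b(d_2)\le b(d_1)b(d_2)\le b(d_1d_2).
\]
By Lemma \ref{proj}(i), it suffices to prove that $\|X\|\le b(d)$ for all finite $X\subset\PGL(V)$. We use induction on $d$, the case $d=1$ being trivial. If $V$ is reducible, or is induced from a proper subgroup of $\widetilde X$, we apply Lemma \ref{formal}(i) or (ii). So we assume that $X$ is irreducible and primitive.

Let $N$ be a minimal normal subgroup of $X$. By Clifford's theorem, $V=U\otimes U'$, where $\widetilde N$ acts irreducibly on $U$ and trivially on $U'$. Since $N\ne1$, we have $\dim U>1$. The group $X$ normalizes the algebra $\End(U)$ and its commutant. Therefore $X\subset X_1\times X_2$ for finite subgroups $X_1\subset\PGL(U)$ and $X_2\subset\PGL(U')$. If $\dim U'>1$, then $\|X\|\le\|X_1\|\|X_2\|\le b(d)$ by induction. So we assume that $N$ is irreducible.

If $N$ is abelian, it is elementary abelian, and the result follows from Lemmas \ref{clifford} and \ref{proj}(i).

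Otherwise $N=T_1\times\dots\times T_k$, where the $T_i$ are non-abelian simple groups permuted transitively by $X$. If $k=1$, we apply Lemma \ref{simple}. Let $k>1$. The groups $\widetilde T_i$ commute with one another, since the $T_i$ are perfect. The algebras they span are semisimple and together generate $\End(V)$. Their centres are thus scalar, so they are matrix algebras whose tensor product is $\End(V)$. Identify each of them with the first, say $\End(U_1)$, by conjugating with an element of $X$ which takes $T_i$ to $T_1$. Then $V\cong U_1^{\otimes k}$, and $X$ lies in the projective image of $\widetilde Y_1\wr S_k$, where $Y_1$ is the normalizer of $T_1$ in $\PGL(U_1)$. The group $Y_1$ is finite, so Lemma \ref{formal}(iv) and induction give
\[
 \|X\|\le\|Y_1\|^k\le b(\dim U_1)^k\le b(d).
\]

For solvable groups we run the same induction with $d^A$ in place of $b(d)$. The reductions preserve solvability, and they leave only the case in which $N$ is irreducible and abelian. By Lemma \ref{clifford} and the minimality of $N$, the solvable group $X/N$ acts faithfully and irreducibly on the vector space $N$, which has $d^2$ elements. By the theorem of P\'alfy \cite{Pa} and Wolf \cite{Wo}, such a group has order at most $|N|^{9/4}$. Thus $|X|\le d^{13/2}$, and \eqref{eq:crude} gives $\|X\|\le d^A$ when $A$ is large enough.
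\end{proof}

\begin{proof}[Proof of Corollary \ref{dedekind}]
We may regard $\chi$ as a faithful character of a finite Galois group $G$. The eigenvalues of an element of prime order $p$ include all primitive $p$-th roots of unity, so every prime factor of $|G|$ is at most $d+1$. Average an optimal expression \eqref{eq:brauer} over the Galois action on character values. If $\lambda$ is a linear character of $H$ of order $h$, the average of its conjugates is
\[
 \frac1{\varphi(h)}\sum_{j\mid h}\mu(j)\Ind_{\ker\lambda^j}^H1,
\]
where $\mu$ and $\varphi$ are the M\"obius and Euler functions. The cost of this expression is $\prod_{p\mid h}\frac{p+1}{p-1}\ll(\log d)^2$. The corollary follows, because the $L$-function of a transitive permutation character is a Dedekind zeta function.
\end{proof}

\section{Proof of Theorem \ref{lower}}

We shall find an element $g$ with $\chi(g)\ne0$ which lies only in very small subgroups among those allowed by Lemma \ref{proj}(ii). We need the following consequence of Aschbacher's theorem \cite{As} and of Liebeck's bound for its almost simple case \cite{Li}; see \cite[Theorems 1.2.1 and 5.2.4]{KL}.

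\begin{lemma}\label{asch}
Let $m\ge13$ and $H\le\GL_m(q)$. At least one of the following holds.
\begin{itemize}
\item[(a)] $H$ is reducible, or is imprimitive, or preserves a non-trivial tensor decomposition (possibly permuting the factors), or can be realized modulo scalars over a proper subfield.
\item[(b)] $H$ is conjugate to a subgroup of $\GL_{m/s}(q^s).s$ for some divisor $s>1$ of $m$.
\item[(c)] $H$ has a normal subgroup $\SL_m(q)$, $\Sp_m(q)$, $\Omega_m^\epsilon(q)$ or $\SU_m(q^{1/2})$, acting naturally.
\item[(d)] $|H|\le(qm)^{O(m)}$.
\end{itemize}
\end{lemma}

Here (d) covers the normalizers of groups of extraspecial type and the remaining almost simple groups. Modulo scalars, the latter have order at most $\max(q^{3m},(m+2)!)$.

For $n>3$, Zsigmondy's theorem provides a prime $r$ modulo which $2$ has order exactly $2n$. We fix such an $r$, and note that $r>2n$.

\begin{lemma}\label{small}
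Let $n$ be large, and suppose that every odd divisor of $n$ is at most $\sqrt n$. Let $H$ be a group of order divisible by $r$ which embeds both in $\GL_{2n}(2)$ and in $\PGL_{2^n}(\C)$. Then $\log|H|\ll n^{3/2}$.
\end{lemma}

\begin{proof}
Let $j$ be the largest divisor of $2n$ such that some subgroup $H_0\le H$ of index at most $j$ embeds in $\GL_m(q)$, where $q=2^j$ and $m=2n/j$. Since $j<r$, the prime $r$ divides $|H_0|$. If $m\le\sqrt n$, then $|H|\le jq^{m^2}\le2n\cdot2^{2n^{3/2}}$, as required. Suppose that $m>\sqrt n$, and apply Lemma \ref{asch} to $H_0$.

In case (a), every prime factor of $|H_0|$ is at most $m$, or divides $|\GL_{m-1}(q)|$, or divides $|\GL_m(q_1)|$ for a proper subfield $\F_{q_1}$. None of these is true of $r$. Case (b) contradicts the maximality of $j$.

In case (c), suppose first that the normal subgroup is $\SU_m(q_0)$, where $q=q_0^2$. Then $H_0\le\F_q^\times\cdot\mathrm{GU}_m(q_0)$, so $r$ divides $q_0^i-(-1)^i$ for some $i\le m$. The order of $q_0$ modulo $r$ is $2m$. It follows that $i=m$ and that $m$ is odd. Then $m$ is an odd divisor of $n$, contrary to $m>\sqrt n$.

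Suppose next that the normal subgroup is linear, symplectic or orthogonal, with simple quotient $T$. Take its preimage in $\SL_{2^n}(\C)$. The derived group of this preimage is quasisimple and has a non-trivial irreducible constituent, so $e(T)\le2^n=q^{m/2}$. Since $q$ is even, \eqref{eq:table} gives $e(T)\gg q^{m-3}$. This is impossible when $n$, and hence $m$, is large.

Only case (d) remains. As $q^m=2^{2n}$ and $m\le2n$, it gives $\log|H|\ll n\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $s$ be the least power of two with $s\ge\sqrt\ell$, and put $n=s\lfloor\ell/s\rfloor$. Then $\ell-2\sqrt\ell<n\le\ell$, and every odd divisor of $n$ is at most $n/s\le\sqrt n$.

Let $V=(\C^2)^{\otimes n}$. Let $W\subset\PGL(V)$ be generated by the matrices
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$
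acting on the individual factors. This is an irreducible elementary abelian $2$-group. By Lemma \ref{clifford}, its normalizer $Y$ satisfies $Y/W\cong\Sp_{2n}(2)$, so $|Y|\ge2^{2n^2}$. We take
\[
 G=\widetilde Y,\qquad\chi=\chi_V+(d-2^n)1_G.
\]

Let $g\in G$ have order $r$, and let $\bar g$ be its image in $Y$. Every non-trivial irreducible representation of $\Z/r$ over $\F_2$ has dimension $2n$, so $\bar g$ acts irreducibly on $W$. This has two consequences. First, conjugation by $g$ permutes the lines in $\End(V)$ spanned by lifts of elements of $W$, and it fixes only the line of scalars. Taking the trace, we find that
\begin{equation}\label{eq:trace}
 |\chi_V(g)|^2=1.
\end{equation}
Second, $C_Y(\bar g)$ meets $W$ trivially. It therefore embeds in the centralizer of $\bar g$ in $\GL(W)$, which is $\F_{2^{2n}}^\times$. Thus
\begin{equation}\label{eq:cent}
 |C_Y(\bar g)|<2^{2n}\le d^2.
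\end{equation}

Take any expression \eqref{eq:brauer} for $\chi$ with complex coefficients. Subtract $(d-2^n)1_G$ and apply Lemma \ref{proj}(ii), which deletes the term just introduced. We obtain an expression for $\chi_V$ in which $H_i\supset Z$ and $\lambda_i$ is faithful on $Z$. Its coefficients are among the original ones, and no index has increased.

Put $\bar H_i=H_i/Z$. The number $|\Ind_{H_i}^G\lambda_i(g)|$ is at most the number of fixed points of $\bar g$ on $Y/\bar H_i$. By \eqref{eq:cent}, this is
\[
 \frac{|C_Y(\bar g)|\,|\bar g^{\,Y}\cap\bar H_i|}{|\bar H_i|}\le d^2.
\]
In view of \eqref{eq:trace}, the terms for which $\bar H_i$ contains a conjugate of $\bar g$ satisfy $\sum|a_i|\ge d^{-2}$.

Consider such a term. The commutator of lifts of two elements of $\bar H_i\cap W$ lies in $Z\cap\ker\lambda_i$, which is trivial. So $\bar H_i\cap W$ is totally isotropic, and in particular it is a proper subspace of $W$. It is invariant under a conjugate of $\bar g$, and is therefore trivial. Hence $\bar H_i$ embeds in $Y/W\subset\GL_{2n}(2)$. It is also a subgroup of $\PGL_{2^n}(\C)$ of order divisible by $r$. By Lemma \ref{small},
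\[
 \log_2[G:H_i]\ge2n^2-O(n^{3/2})=2\ell^2-O(\ell^{3/2}).
\]
This proves the first assertion. Together with Theorem \ref{upper}, it gives the formula for $B(d)$.
\end{proof}

\section{Zeros and poles of Artin--Hecke $L$-functions}

We refer to Tate \cite{Ta} for the Weil group and the formalism of its $L$-functions.

\begin{proof}[Proof of Theorem \ref{zeros}]
The functions $\log L(s,\rho)$ and $\Lo(\rho,t)$ are additive in $\rho$. They are also unchanged by induction from a finite extension of $K$. Since $B(d)$ is non-decreasing, we may assume that $\rho$ is irreducible and primitive. The representation $\rho$ factors through a relative Weil group $W_{E/K}$, in which the id\`ele class group of $E$ is an abelian normal subgroup of finite index. By primitivity, that subgroup acts by scalars (see \cite[\S2.2]{Ta}). So $\rho$ has finite projective image $X$, and $\rho(W_K)\subset\mathbb T\widetilde X$, where $\mathbb T$ is the group of scalars of modulus one.

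Choose an integral expression $\chi_V=\sum a_i\Ind_{H_i}^{\widetilde X}\lambda_i$, normalized as in Lemma \ref{proj}(ii), with
\[
 \sum_i|a_i|D_i\le B(d),\qquad D_i=[\widetilde X:H_i].
\]
Extend $\lambda_i$ to $\mathbb TH_i$ by setting $\lambda_i(z)=z$ on $\mathbb T$. The identity then holds on $\mathbb T\widetilde X$. The subgroup $\rho^{-1}(\mathbb TH_i)$ is the Weil group of an extension $E_i/K$ of degree $D_i$, and $\psi_i=\lambda_i\circ\rho$ is a unitary Hecke character of $E_i$. Let $\rho_i$ be the representation of $W_K$ induced from $\psi_i$. Then
\begin{equation}\label{eq:factor}
 L(s,\rho)=\prod_iL(s,\psi_i)^{a_i},\qquad\Lo(\psi_i,t)=\Lo(\rho_i,t).
\end{equation}

We next compare the conductors of $\rho_i$ and $\rho$. At a finite place, the conductor exponent of a representation on a space $U$ is
\[
 \int_{-1}^\infty\operatorname{codim}U^{I^y}\,dy,
\]
where the $I^y$ are the ramification groups in the upper numbering. The integrand for $\rho_i$ is at most $D_i$. It vanishes whenever the integrand for $\rho$ does, because $\ker\rho\subset\ker\rho_i$. Hence $\mathfrak f(\rho_i)$ divides $\mathfrak f(\rho)^{D_i}$.

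At an infinite place $v$, the connected group $\C^\times\subset W_{K_v}$ acts on $V$ by scalars, say by $z\mapsto(z/|z|)^{m_v}|z|^{2it_v}$. It acts on the space of $\rho_i$ by the same scalars. For both representations, every parameter $\kappa_j$ at $v$ is therefore $|m_v|/2+it_v$ or $|m_v|/2+1+it_v$. Combining the finite and infinite places, we obtain
\begin{equation}\label{eq:cond}
 \Lo(\rho_i,t)\ll D_i\,\Lo(\rho,t).
\end{equation}

For a Hecke $L$-function, \eqref{eq:count} and \eqref{eq:logder} hold with $B(d)$ replaced by $1$ and with absolute constants. This is \cite[Proposition 5.7]{IK}, after a vertical translation if the character is a power of the norm. (The trivial zeros in the box number at most a constant times the degree of the field, which is admissible.) We multiply these estimates by $|a_i|$ and $a_i$ respectively, and sum over $i$. The theorem follows from \eqref{eq:factor} and \eqref{eq:cond}. If $\rho$ has solvable image, then $X$ is solvable, and we use the second bound of Theorem \ref{upper}.
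\end{proof}

\begin{proof}[Proof of Corollary \ref{primes}]
The sum equals
\[
 \frac1{2\pi i}\int_{(2)}-\frac{L'}{L}(s,\rho)\,\Gamma(s)x^s\,ds.
\]
Since $\rho$ is irreducible of dimension at least two, $L(s,\rho)$ has no zero or pole on $\Re s=1$ by \cite{We}. We move the contour to $\Re s=\frac14$. By Theorem \ref{zeros}, the horizontal segments may be chosen so that their contribution tends to zero.

We have $\Lo(\rho,t)\ll\Lo(\rho,0)\log(|t|+2)$, and $\Gamma(s)$ decays exponentially on vertical lines. By \eqref{eq:count}, the residues therefore contribute $O(B(d)\Lo(\rho,0)\sqrt x)$. The new line is at distance at least $\frac14$ from every zero and pole. By \eqref{eq:count} and \eqref{eq:logder}, the integral along it is $O(B(d)\Lo(\rho,0)x^{1/4})$.
\end{proof}

\end{document}
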